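\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1_{\mathcal B}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\newcommand{\bZ}{\mathbf Z}

\title{Weyl laws and resonance expansions for general trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
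For almost every metric with Euclidean ends, of any sufficiently high finite smoothness, we show that the number of resonances in a strip obeys a Weyl law whose coefficient is the volume of the trapped set. In deep strips it is bounded above and below by volumes of trajectories trapped for logarithmic times. In odd dimensions, waves are convergent sums over resonances and the counting function in discs has Weyl asymptotics. Nothing is assumed about the geodesic flow, and the Weyl laws have versions for smooth metrics. The key step is a polynomial bound on the continued resolvent away from its poles.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected manifold of dimension $d\geq2$, made of a compact manifold with boundary $\B$ and of $n_e\geq1$ ends, each a copy of $\{y\in\mathbb R^d:|y|\geq1\}$. We consider metrics $g$ which are Euclidean on the ends and of class $C^k$, where $k_0\leq k\leq\infty$ and $k_0$ depends only on $d$. The resolvent
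$$
R_g(\lambda)=(-\Delta_g-\lambda^2)^{-1}:L^2_{\rm comp}(M)\to L^2_{\rm loc}(M)
$$
continues meromorphically from $\Im\lambda>0$ to $|\arg\lambda|<\pi$, and to $\mathbb C$ if $d$ is odd. Its poles are the resonances, which we count with multiplicity.

For arbitrary smooth $g$, Dyatlov--Galkowski~\cite{DG} bounded the number of resonances in a strip from above by the volume of the trajectories which stay in $\B$ for a logarithmic time. They note that lower bounds are difficult. They also relate resonance counting to wave decay, but only heuristically, since resonance expansions are rarely available. This paper proves lower bounds, asymptotics, and expansions for almost every metric.

We first explain what `almost every' means. Extend the coordinate $y$ of each end to a collar $\{r_0\leq|y|\leq1\}\subset\B$. Put $r=|y|$, and $r=r_0$ on the rest of $\B$. Fix \emph{any} metric $g_0$ as above and write its matrix on each collar as $\exp F_0$. Let $S_i$ be a basis of the real symmetric $d\times d$ matrices of trace zero, and $e_m(y)=\cos(m\cdot y)+\sin(m\cdot y)$. We put $g=g_0$ off the collars, and on each collar
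\begin{equation}\label{e:random}
g=\exp F,\qquad F=F_0+\chi(r)\sum_{m\in\mathbb Z^d}\sum_i X_{m,i}\,\sigma_m e_m(y)S_i .
\end{equation}
All the coefficients $X_{m,i}$, for all collars, are independent and uniform in $[-1,1]$. The function $\chi\in C^k(\mathbb R)$ is supported in $[r_0,1]$, and $\sum\sigma_m\langle m\rangle^j<\infty$ for all finite $j\leq k$. Thus $g\in C^k$. We require that for some $c>0$ and all small $\delta>0$,
\begin{equation}\label{e:nondeg}
\sigma_m\geq c\langle m\rangle^{-\omega(|m|)},\qquad \chi(1-\delta)\geq c\,\delta^{\omega(1/\delta)},
\end{equation}
where $\omega\geq1$ is nondecreasing and $\omega(e^t)\leq2\omega(t)$. In particular $\omega(t)=\mathcal O(\log t)$.

If $k<\infty$ one can take $\omega$ constant. If $k=\infty$ then $\omega$ is unbounded, but may grow as slowly as desired. The perturbation can be arbitrarily small, so the metrics covered by our theorems are dense in $C^k$. Moreover, it need not change the trapped set, see~\S\ref{s:examples}.

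\subsection{Weyl laws in strips}

Let $\varphi_t$ be the homogeneous geodesic flow of $g$ on $T^*M\setminus0$, $K$ its trapped set, and $\pi$ the projection to $M$. Put
\begin{align*}
\N(R,\beta)&=\#\{\text{resonances in }[R,2R]+i[-\beta,0]\},\\
\V(t)&=(2\pi)^{-d}\Vol\{(x,\xi): 1\leq|\xi|_g\leq2,\ x\in\B,\ \pi(\varphi_t(x,\xi))\in\B\}.
\end{align*}
Up to normalization $\V$ is the function used in~\cite{DG}. It decreases to
$$
\V(\infty)=(2\pi)^{-d}\Vol\big(K\cap\{1\leq|\xi|_g\leq2\}\big).
$$
Our simplest statement identifies the leading term of $\N$.

\begin{theorem}\label{t:weyl}
If $\omega$ is bounded, then for almost every $g$ and all $\beta>0$,
\begin{equation}\label{e:weyl}
\N(R,\beta)=\V(\infty)R^d+o(R^d)\quad\text{as }R\to\infty .
\end{equation}
For general $\omega$, almost every $g$ satisfies $\limsup R^{-d}\N(R,\beta)=\V(\infty)$ for all $\beta>0$, and satisfies~\eqref{e:weyl} provided $\omega(t)^4(\V(t)-\V(\infty))\to0$.
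\end{theorem}

By~\cite[Theorem~1]{DG}, a smooth metric whose trapped set has volume zero has $\N(R,\beta)=o(R^d)$. Theorem~\ref{t:weyl} gives the converse almost surely. The next result also applies when the volume is zero.

\begin{theorem}\label{t:twosided}
Let $\omega$ be bounded. For almost every $g$ with $K\neq\emptyset$ there is $A>0$ with the following property. For all $\beta\geq A$ and $\e>0$ there is $c>0$ such that for large $R$,
\begin{equation}\label{e:twosided}
(1-\e)\,\V\big(A\beta^{-1}\log R\big)\ \leq\ R^{-d}\N(R,\beta)\ \leq\ (1+\e)\,\V(c\log R).
\end{equation}
\end{theorem}

The upper bounds in both theorems hold for every metric, and come from an escape function and a trace inequality. For the lower bounds we deform a contour to approximate the cutoff propagator, at a logarithmic time, by an operator of rank at most $\N(R,\beta)$. This rank is at least the number of states which have not yet escaped. The deformation requires the following resolvent bound.

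\subsection{Resolvent bounds and resonance expansions}

Our main result is

\begin{theorem}\label{t:resolvent}
For each $A>0$ there is $N$ such that for almost every $g$,
\begin{equation}\label{e:resolvent}
\|\one R_g(\lambda)\one\|_{L^2\to L^2}\leq|\lambda|^{N\omega(|\lambda|)^2}
\end{equation}
for all large $\lambda$ with $|\arg\lambda|\leq3\pi/4$ whose distance to the resonances is at least $|\lambda|^{-A}$.
\end{theorem}

For bounded $\omega$ the bound is polynomial, with an exponent independent of $\Im\lambda$. The idea is as follows. Resonances are the zeros of a determinant $D$, which is holomorphic in the parameters $X_{m,i}$. Since the Green function is symmetric, the leading part of the Hessian of $\log D$ in these parameters consists of Fourier coefficients of \emph{squares} of derivatives of the Green function. Hence the Hessian controls the whole resolvent. On the other hand, crude exponential bounds on a holomorphic function give polynomial bounds on its logarithmic derivatives at most points.

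Theorem~\ref{t:resolvent} gives an expansion of the kind postulated in~\cite[\S1.2]{DG}.

\begin{theorem}\label{t:expansion}
Let $d$ be odd and $\omega$ bounded. There is $N$ such that the following holds for almost every $g$. Let $f$ be supported in $\B$ and lie in the domain of $\Delta_g^N$. Let $u$ solve $(\partial_t^2-\Delta_g)u=0$, $u(0)=0$, $\partial_tu(0)=f$. Then for all $t\geq0$,
\begin{equation}\label{e:expansion}
u(t)=-i\lim_{j\to\infty}\sum_{|\lambda_0|<R_j}\ \Res_{\lambda=\lambda_0}\big(e^{-it\lambda}R_g(\lambda)f\big)\quad\text{in }L^2(\B),
\end{equation}
where $\lambda_0$ runs over resonances and $R_j\to\infty$ depends only on $g$. For almost every $\beta>0$, keeping only the terms with $\Im\lambda_0>-\beta$ gives an error $\mathcal O(e^{-\beta t})\|(1-\Delta_g)^Nf\|_{L^2}$. The generalized resonant states span a dense subspace of $L^2(\B)$.
\end{theorem}

It also lets us count the resonances which lie deeper.

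\begin{theorem}\label{t:global}
For any $\omega$ and almost every $g$:

1. If $\beta(R)/(\omega(R)^2\log R)\to\infty$ and $\beta(R)/R\to0$, then $R^{-d}\N(R,\beta(R))\to\V(0)$.

2. If $d$ is odd, the number of resonances with $|\lambda|\leq R$ is
$$
\Big(2(2\pi)^{-d}\Vol\{x\in\B,\ |\xi|_g\leq1\}+n_eA_d\Big)R^d+o(R^d).
$$
\end{theorem}

Here $A_d$ is the constant of Stefanov~\cite[Theorem~1]{St06}: the exterior Dirichlet problem for the unit ball has $A_dR^d+o(R^d)$ resonances with $|\lambda|\leq R$.

Theorems~\ref{t:resolvent}--\ref{t:global} are false for flat $\mathbb R^3$, so some metrics must be excluded. We do not know whether~\eqref{e:weyl} holds for all metrics. Theorem~\ref{t:twosided} concerns finite smoothness, and it does not address the fractal Weyl conjecture for smooth hyperbolic trapping.

\subsection{Previous results}

Fractal upper bounds for hyperbolic trapping go back to Sj\"ostrand~\cite{Sj90}; see~\cite{SZ07} and the review~\cite{Zw17}. Stefanov~\cite{St03} bounded the number of resonances very close to the real axis by the volume of $K$. Lower bounds of order $R^d$ have required special structure. Examples are accurate quasimodes (Tang--Zworski~\cite{TZ98}, Stefanov~\cite{St99}), such as those on KAM tori (Popov~\cite{Po}), and a reflecting interface (Cardoso--Popov--Vodev~\cite{CPV}). For hyperbolic trapping, trace formulas give much smaller lower bounds, see Schenck~\cite{Sc}.

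Asymptotics in discs were obtained by Zworski in dimension one and for radial potentials~\cite{Zw87,Zw89}. Stefanov~\cite{St06} showed that the constant in Theorem~\ref{t:global} bounds the integrated counting function in general. Christiansen~\cite{Ch}, Dinh--Vu~\cite{DV}, and Cunningham~\cite{Cu} treated generic potentials, using holomorphic families which contain a radial example.

The closest work is that of Sj\"ostrand~\cite{Sj14}. For $h$-dependent random potentials in a strictly convex domain, he proved a Weyl law with high probability in boxes of depth $h^{2/3}$. That scale does not detect trapping. He asked for an almost sure result for a fixed operator, and for one with a smooth cutoff. Part~1 of Theorem~\ref{t:global} provides both, for metrics.

Resonance expansions are classical without trapping, see~\cite{DZ}. For general trapping, Tang--Zworski~\cite{TZ00} and Burq--Zworski~\cite{BZ} expand in resonances very close to the real axis, using exponential a priori bounds. Lafontaine--Spence--Wunsch~\cite{LSW} prove polynomial bounds at most \emph{real} frequencies. Completeness inside a cavity is known in one-dimensional models~\cite{CLY}, and is widely assumed in optics~\cite{La}.

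Several tools below are borrowed. The use of complex symmetry for multiplicative random perturbations is due to Sj\"ostrand~\cite{Sj09}, and the reduction by the exterior Dirichlet-to-Neumann map appears in~\cite{Sj14}. Cartan-type estimates in the random parameters are used there and by Bourgain~\cite{Bo}. Bounding a Green function by varying the disorder near its two arguments is in the spirit of Aizenman--Molchanov~\cite{AM}.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:prelim} collects facts on the flow, semiclassical analysis, and holomorphic functions.
\item \S\ref{s:reduction} reduces the resolvent to a finite symmetric matrix.
\item \S\ref{s:resolvent} proves Theorem~\ref{t:resolvent}.
\item \S\ref{s:strips} proves Theorems~\ref{t:weyl} and~\ref{t:twosided}.
\item \S\ref{s:global} proves Theorems~\ref{t:expansion} and~\ref{t:global}.
\item \S\ref{s:examples} gives examples.
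\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{The geodesic flow}

A geodesic which leaves $\B$ never returns. Let $\tau_\pm\in[0,\infty]$ be the forward and backward exit times from $\B$. Let $\mu$ be the measure $(2\pi)^{-d}dx\,d\xi$ on $\{x\in\B,\ 1\leq|\xi|_g\leq2\}$. Since $\varphi_t$ preserves volume,
\begin{equation}\label{e:exit}
\mu\{\tau_+\geq s,\ \tau_-\geq s'\}=\V(s+s').
\end{equation}
For small $\delta_1>0$ we have $(r^2)''\geq1$ along unit speed geodesics in $\{r\geq1-\delta_1\}$. Hence $\min(\tau_+,\tau_-)\geq1$ implies $r<1-\delta_1$. We can therefore fix
\begin{equation}\label{e:chi1}
\chi_1\in C_c^\infty(\B^\circ;[0,1]),\qquad \chi_1=1\ \text{ wherever }\min(\tau_+,\tau_-)\geq1 .
\end{equation}
Derivatives of $\varphi_t$ of any fixed order less than $k$ grow at most exponentially. Considering a small ball around a point of $K$, we get
\begin{equation}\label{e:Vlower}
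K\neq\emptyset\quad\Longrightarrow\quad\V(t)\geq C^{-1}e^{-Ct}.
\end{equation}
We also use $p=|\xi|_g^2$ and its flow $\Phi_t=\exp(tH_p)=\varphi_{2|\xi|_gt}$.

\subsection{Semiclassical analysis}

Put $h=1/R$, $P=-h^2\Delta_g$, and $U(t)=e^{-itP/h}$. Let $\mathcal S_\rho$ be the class of $h$-dependent functions which are supported in a fixed compact subset of $T^*M\setminus0$ and have $C^{k_0-3}$ norm $\mathcal O(h^{-\rho})$. Write $\equiv$ for equality up to an operator with norm $\mathcal O(h^{1/4})$ and Hilbert--Schmidt norm $\mathcal O(h^{1/4-d/2})$.

We need only the leading order of the semiclassical calculus~\cite[Chapters~4 and~14]{Zw12}. Its remainders involve a number of derivatives of the symbols and of $g$ which depends only on $d$. So if $k_0$ is large and $\rho$ is small, depending on $d$, then for $a,b\in\mathcal S_\rho$ and $\zeta\in C_c^\infty(M)$,
\begin{equation}\label{e:calculus}
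\begin{gathered}
\Op(a)\Op(b)\equiv\Op(ab),\qquad\zeta\Op(a)\equiv\Op(\zeta a),\\
\Op(a)^*\equiv\Op(\bar a),\qquad \tfrac ih[P,\Op(a)]\equiv\Op(H_pa).
\end{gathered}
\end{equation}
The last formula also holds for the complex scaled operator in~\S\ref{s:upper}. Moreover
\begin{equation}\label{e:norms}
\begin{gathered}
\|\Op(a)\|\leq\sup|a|+\mathcal O(h^{1/4}),\qquad \Re\Op(a)\geq\inf\Re a-\mathcal O(h^{1/4}),\\
\|\Op(a)\|_{\HS}=(2\pi h)^{-d/2}\big(\|a\|_{L^2}+\mathcal O(h^{1/4})\big).
\end{gathered}
\end{equation}
For fixed $\theta\in C_c^\infty((0,\infty))$ we have
\begin{equation}\label{e:funcal}
\|\theta(P)\zeta-\Op(\theta(p)\zeta)\|\to0\quad\text{as }h\to0.
\end{equation}
Finally, suppose $t=\mathcal O(\log R)$ and $a\circ\Phi_{-s}$ is bounded in $\mathcal S_\rho$ for $0\leq s\leq t$. Integrating the commutator formula gives Egorov's theorem:
\begin{equation}\label{e:egorov}
\|U(t)\Op(a)U(-t)-\Op(a\circ\Phi_{-t})\|_{\HS}=\mathcal O(h^{1/5-d/2}).
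\end{equation}

\subsection{Holomorphic functions}

\begin{lemma}\label{l:cartan}
Let $O\subset\mathbb C$ be a bounded domain, $z_0\in O$, and $O'\subset O$ compact. Suppose $D$ is holomorphic on $O$, $|D|\leq e^L$, and $|D(z_0)|\geq e^{-L}$, where $L\geq1$. Then $\|\log|D|\|_{L^2(O')}\leq CL$, and $D$ has at most $CL$ zeros in a fixed neighborhood of $O'$. At points of $O'$ whose distance to these zeros is at least $\eta\in(0,1/2)$,
$$
\log|D|\geq-CL\log(1/\eta),\qquad|(\log D)'|\leq CL\eta^{-1},\qquad|(\log D)''|\leq CL\eta^{-2}.
$$
Here $C$ depends only on $O,O',z_0$.
\end{lemma}

\begin{proof}
The subharmonic functions $L^{-1}\log|D|$ form a bounded set in $L^1_{\rm loc}(O)$, see \cite[Theorem~4.1.9]{Ho}. This bounds the number of zeros $z_j$ in a neighborhood $O''\Subset O$ of $O'$. The function $\log|D|-\sum\log|z-z_j|$ is harmonic on $O''$ with $L^1$ norm $\mathcal O(L)$. So it and its derivatives are $\mathcal O(L)$ on $O'$. All the claims follow.
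\end{proof}

We work with large $R$ and $\lambda\in R\Omega$, where
$$
\Omega=\{\tfrac18<|z|<8,\ |\arg z|<\tfrac{7\pi}8\},\qquad\Omega'=\{\tfrac16\leq|z|\leq6,\ |\arg z|\leq\tfrac{5\pi}6\}.
$$
On a spherical harmonic of degree $\ell$, the outgoing solution in an end is $r^{1-d/2}H_\nu(\lambda r)$. Here $\nu=\ell+d/2-1$ and $H_\nu=H^{(1)}_\nu$ is the Hankel function. The logarithmic derivative of this solution at $r=1$ is
$$
N_\nu(\lambda)=1-\frac d2+\frac{\lambda H_\nu'(\lambda)}{H_\nu(\lambda)}=1-\frac d2-\nu+\frac{\lambda H_{\nu-1}(\lambda)}{H_\nu(\lambda)} .
$$

\begin{lemma}\label{l:hankel}
We have $N_\nu(iR)<0$ and $|H_\nu(iR)|\geq e^{-2R}$. There are $C_0,C$ such that for $\lambda\in R\Omega$:

1. If $\nu\geq C_0R$, then $H_\nu(\lambda)\neq0$, $\Re N_\nu(\lambda)\leq0$, and $|N_\nu(\lambda)|\leq3\nu$.

2. If $\nu<C_0R$, then $|H_\nu(\lambda)|+|\lambda H'_\nu(\lambda)|\leq e^{CR}$.
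\end{lemma}

\begin{proof}
We use standard formulas from~\cite[Chapter~10]{DLMF}. The first sentence holds because $H_\nu(iR)$ is a constant of modulus $2/\pi$ times the modified Bessel function $K_\nu(R)$, which is positive, decreasing in $R$, and increasing in $\nu$.

For bounded $\nu$ we have $|H_\nu(\lambda)|\leq Ce^{8R}$. The recurrence $H_{\nu+1}=2\nu\lambda^{-1}H_\nu-H_{\nu-1}$ then gives part~2 for any $C_0$. In particular $|H_{\nu_1}|\leq e^{C_1R}$, where $\nu_1$ is the first index exceeding $8R$. Next,
$$
J_{\nu+1}H_\nu-J_\nu H_{\nu+1}=\frac{2i}{\pi\lambda},\qquad|J_\nu(\lambda)|\leq\frac{|\lambda/2|^\nu e^{|\lambda|}}{\Gamma(\nu+1)} .
$$
If $C_0$ is large, this forces $\max(|H_\nu|,|H_{\nu+1}|)>e^{C_1R}$ for $\nu$ near $C_0R/2$. Hence $|H_\nu|>|H_{\nu-1}|$ for some $\nu\in(\nu_1,C_0R)$. Since $2\nu/|\lambda|\geq2$, the recurrence propagates this inequality to all larger $\nu$. Part~1 follows.
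\end{proof}

\section{Reduction to a symmetric matrix}\label{s:reduction}

We write $X_\alpha$ for the parameters in~\eqref{e:random}, where $\alpha$ consists of $m$, $i$, and a choice of collar. Constants in this section and the next are uniform in $X$. Since $\tr S_i=0$, the volume form does not depend on $X$.

\subsection{The determinant}

Let $Y_j$ be a real orthonormal basis of spherical harmonics on $\partial\B$, with indices $\nu_j$, and put $u^{(j)}=\int_{\partial\B}uY_j$. On $H^1(\B)$ consider the symmetric \emph{bilinear} form
$$
Q(u,v)=\int_\B\big(\langle du,dv\rangle_g-\lambda^2uv\big)\,d\mathrm{vol}-\sum_jN_{\nu_j}(\lambda)u^{(j)}v^{(j)}.
$$
We identify forms with operators from $H^1(\B)$ to its dual. For $\Im\lambda>0$, Green's formula gives $\one R_g(\lambda)\one=Q^{-1}$ on $L^2(\B)$.

Put $\Lambda=C_2R$ with $C_2$ large. Let $\Pi$ be the orthogonal projection onto the Neumann eigenfunctions of $(\B,g_0)$ with eigenvalue at most $\Lambda^2$. Define $B:H^1(\B)\to\mathbb C^n$ by listing the coefficients of $\Pi u$ in a real orthonormal eigenbasis, followed by the $u^{(j)}$ with $\nu_j<C_0R$. There are $\mathcal O(R^d)$ coordinates of the first kind and $\mathcal O(R^{d-1})$ of the second. Define the diagonal matrices
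$$
\bN=\operatorname{diag}\big(\Lambda^2,\,N_{\nu_j}(\lambda)\big),\qquad\bH=\operatorname{diag}\big(1,\,H_{\nu_j}(\lambda)\big),
$$
and put $\widetilde Q=Q+B^t\bN B$. By Lemma~\ref{l:hankel}, $\widetilde Q$ is holomorphic in $\lambda\in R\Omega$. Since $\Lambda\|(I-\Pi)u\|\leq C\|du\|$, for large $C_2$ we have
\begin{equation}\label{e:coercive}
\Re\widetilde Q(u,\bar u)\geq c\big(\|du\|^2+\Lambda^2\|u\|^2\big).
\end{equation}
Thus $\widetilde Q^{-1}$ is uniformly bounded. Put
$$
\bZ=B\widetilde Q^{-1}B^t,\qquad\bE=I-\bN\bZ,\qquad\bW=\bE^{-1}\bN,\qquad D=\det(\bH\bE).
$$
The matrices $\bZ,\bW$ are symmetric, $\|\bZ\|\leq C$, and $D$ is holomorphic on $R\Omega$.

\begin{lemma}\label{l:det}
1. The zeros of $D$ are the resonances in $R\Omega$, with multiplicity, and
\begin{equation}\label{e:woodbury}
\one R_g(\lambda)\one=\widetilde Q^{-1}+\widetilde Q^{-1}B^t\bW B\widetilde Q^{-1}.
\end{equation}

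2. With $L=CR^{d+1}$ we have $|D|\leq e^L$, $|D(iR)|\geq e^{-L}$, and $\|\bW\|\leq e^L/|D|$.

3. There is $s_0>0$ such that $D$ stays holomorphic and bounded by $e^L$ when one or two of the $X_\alpha$ are shifted by complex numbers of modulus less than $s_0$.
\end{lemma}

\begin{proof}
1. The right-hand side of~\eqref{e:woodbury} inverts $Q=\widetilde Q-B^t\bN B$. So~\eqref{e:woodbury} follows by continuation from $\Im\lambda>0$.

For multiplicities, consider the boundary problem
$$
\mathcal A(\lambda)u=\Big((-\Delta_g-\lambda^2)u,\ \big(\kappa_j(\partial_ru-N_{\nu_j}u)^{(j)}\big)_j\Big)\in L^2(\B)\oplus H^{-1/2}(\partial\B)
$$
on $\{u\in H^1:\Delta_gu\in L^2\}$. Here $\kappa_j=H_{\nu_j}(\lambda)$ if $\nu_j<C_0R$, and $\kappa_j=1$ otherwise. This family is holomorphic. Composing it with the inverse of the boundary problem for $\widetilde Q$ gives the identity plus a finite rank operator, with determinant $D$. By Gohberg--Sigal theory~\cite[\S C.4]{DZ}, the order of $D$ at $\lambda_0$ is the dimension of the space of singular parts of meromorphic germs $u(\lambda)$ with $\mathcal A(\lambda)u(\lambda)$ holomorphic.

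The multiplicity of the resonance is the dimension of the space of singular parts of outgoing germs on $M$ for which $(-\Delta_g-\lambda^2)u$ is holomorphic and compactly supported, see~\cite[\S4.2]{DZ}. Now each boundary component of $\mathcal Au$ is the Wronskian of $u$ with an outgoing solution whose Cauchy data are holomorphic and nonzero. So it is holomorphic exactly when the Cauchy data of $u$ are outgoing up to a holomorphic term. Hence restriction to $\B$ identifies the two spaces.

2. By Lemma~\ref{l:hankel}, $\bH\bE$ and $\bH\bN$ have norms at most $e^{CR}$. Since $n=\mathcal O(R^d)$, this bounds $D$. It also bounds $\bW=(\bH\bE)^{-1}\bH\bN$, by Cramer's rule. At $\lambda=iR$ the form $Q$ is coercive and $\bE^{-1}=I+\bN BQ^{-1}B^t$. So $\|(\bH\bE)^{-1}\|\leq e^{CR}$ there, which gives the lower bound.

3. Small complex shifts preserve~\eqref{e:coercive}, since the $\sigma_m$ are bounded.
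\end{proof}

\subsection{Observation from the collars}

Let $u_j=\widetilde Q^{-1}B^t\mathbf e_j$, where $\mathbf e_j$ is the standard basis of $\mathbb C^n$. For $x,y$ in the collars define the $d\times d$ matrix
$$
\bG(x,y)=\sum_{j,l}\bW_{jl}\,\nabla u_j(x)\,\nabla u_l(y)^T,
$$
where $\nabla$ is the coordinate gradient. We fix $A_1>0$ and assume that
\begin{equation}\label{e:regular}
\|\bN\|\leq R^{A_1},\qquad|\Im\lambda^2|\geq R^{-A_1},\qquad|D(\lambda)|\geq\exp(-R^{d+2}).
\end{equation}
Constants may now depend on $A_1$.

\begin{lemma}\label{l:observe}
Put $\delta=R^{-4A_1-1}$ and $\Sigma=\{1-5\delta\leq r\leq1-\delta\}$. Under~\eqref{e:regular},
$$
\|\bW\|\leq R^C\Big(1+\sup_{\Sigma\times\Sigma}|\bG|\Big).
$$
\end{lemma}

\begin{proof}
For $b\in\mathbb C^n$ put $u=\widetilde Q^{-1}B^tb$ and $Tb=\nabla u|_\Sigma\in L^2(\Sigma)$. We claim that
\begin{equation}\label{e:observe}
|b|\leq R^C\big(|\bE b|+\|Tb\|\big).
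\end{equation}
We have $\|u\|_{H^1}\leq C|b|$ and $b=\bE b+\bN Bu$. The trace inequality gives $|Bu|\leq C\|u\|^{1/2}|b|^{1/2}$, where $\|\cdot\|$ is the $L^2$ norm. Therefore
\begin{equation}\label{e:obs1}
|b|\leq2|\bE b|+CR^{2A_1}\|u\|.
\end{equation}
Since $Qu=B^t\bE b$, we have $(-\Delta_g-\lambda^2)u=f$ in $\B^\circ$ with $\|f\|\leq|\bE b|$.

Take cutoffs $\zeta,\zeta'$ varying on the scale $\delta$. The function $\zeta$ is supported in $\Sigma$ and equals $1$ on $\{1-4\delta\leq r\leq1-2\delta\}$. The function $\zeta'$ equals $1$ for $r\leq1-4\delta$ and $0$ for $r\geq1-2\delta$. Pairing the equation with $\zeta^2\bar u$ and using $|\lambda|\geq1$ gives
$$
\|\zeta u\|\leq C\delta^{-1}\big(\|Tb\|+\|f\|\big).
$$
Since $\Delta_g$ is self-adjoint,
$$
\|\zeta'u\|\leq R^{A_1}\|(-\Delta_g-\lambda^2)\zeta'u\|\leq CR^{A_1}\delta^{-3}\big(\|Tb\|+\|f\|\big).
$$
Finally $\|(1-\zeta')u\|\leq C\delta^{1/2}\|u\|_{H^1}\leq C\delta^{1/2}|b|$. By the choice of $\delta$, this term can be absorbed in~\eqref{e:obs1}. This proves~\eqref{e:observe}.

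Applying~\eqref{e:observe} to vectors in the range of $\bW$ gives $\|\bW\|\leq R^C(1+\|T\bW\|)$. By symmetry, $\|T\bW\|=\|\bW T^t\|$. Applying~\eqref{e:observe} again gives $\|\bW T^t\|\leq R^C(1+\|T\bW T^t\|)$. The operator $T\bW T^t$ has integral kernel $\bG$, which finishes the proof.
\end{proof}

\section{Proof of the resolvent bound}\label{s:resolvent}

Write $\partial_\alpha=\partial/\partial X_\alpha$, $|\alpha|=|m|$, and $\omega=\omega(R)$.

\subsection{The Hessian controls the resolvent}

\begin{lemma}\label{l:hessian}
There is $C_3$ such that, with $m_*=R^{C_3\omega}$, the conditions~\eqref{e:regular} imply
$$
\|\bW\|^2\leq R^{C\omega^2}(1+\mathcal H),\qquad\mathcal H:=\max_{|\alpha|,|\alpha'|\leq m_*}|\partial_\alpha\partial_{\alpha'}\log D|.
$$
\end{lemma}

\begin{proof}
Put $w=\|\bW\|$. We have $\partial_\alpha\log D=-\tr(\bW\partial_\alpha\bZ)$ and $\partial_\alpha\bW=\bW(\partial_\alpha\bZ)\bW$. Also $\|\partial_\alpha\partial_{\alpha'}\bZ\|\leq C$. Hence
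\begin{equation}\label{e:hess}
\partial_\alpha\partial_{\alpha'}\log D=-\tr\big(\bW(\partial_\alpha\bZ)\bW(\partial_{\alpha'}\bZ)\big)+\mathcal O(R^dw).
\end{equation}
Put $\Xi_i(x)=\partial_s\exp(-F(x)-sS_i)|_{s=0}$, and write $d\mathrm{vol}=\varrho\,dx$ on the collars. Differentiating $\widetilde Q^{-1}$ gives
$$
(\partial_\alpha\bZ)_{jl}=-\sigma_m\int\chi\,e_m\,(\nabla u_j)^T\,\Xi_i\,\nabla u_l\ \varrho\,dx .
$$
Since $\bW$ is symmetric, the trace in~\eqref{e:hess} equals
\begin{equation}\label{e:fourier}
\sigma_m\sigma_{m'}\iint\Psi_{ii'}(x,y)\,e_m(x)e_{m'}(y)\,dx\,dy,
\end{equation}
where $x,y$ run over the collars of $\alpha,\alpha'$ and
$$
\Psi_{ii'}=(\chi\varrho)(x)\,(\chi\varrho)(y)\,\Theta_{ii'},\qquad\Theta_{ii'}=\tr\big(\Xi_i(x)\,\bG(x,y)\,\Xi_{i'}(y)\,\bG(x,y)^T\big).
$$

We first claim that, pointwise,
\begin{equation}\label{e:null}
|\bG|^2\leq C\max_{i,i'}|\Theta_{ii'}|.
\end{equation}
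The matrices $\Xi_i(x)$ span the symmetric matrices $\Xi$ with $\tr(e^{F(x)}\Xi)=0$. So their complex span contains $vv^T$ for every $v\in\mathbb C^d$ with $v^Te^{F(x)}v=0$. If all $\Theta_{ii'}$ vanish, then $(v^T\bG v')^2=0$ for all such null vectors $v$ at $x$ and $v'$ at $y$. Null vectors span $\mathbb C^d$ since $d\geq2$, so $\bG=0$. Now~\eqref{e:null} follows by homogeneity and compactness.

By~\eqref{e:nondeg}, $\chi\geq R^{-C\omega}$ on $\Sigma$. Thus Lemma~\ref{l:observe} and~\eqref{e:null} give
\begin{equation}\label{e:w1}
w^2\leq R^{C\omega}\big(1+\max\sup|\Psi_{ii'}|\big),
\end{equation}
where the maximum is over $i,i'$ and pairs of collars.

We next bound the Lipschitz constant of $\Psi_{ii'}$. In $\B^\circ$, the function $(-\Delta_g-\lambda^2)u_j$ lies in the range of $\Pi$ and has norm $\mathcal O(R^2)$. Interior elliptic estimates, first for $\Delta_{g_0}$ and then for $\Delta_g$, give on the collars
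$$
|\nabla u_j|+|\nabla^2u_j|\leq R^C(1-r)^{-d/2-2}.
$$
For large $k_0$, both $\chi$ and $\chi'$ are $\mathcal O((1-r)^{d+4})$. So $\Psi_{ii'}$ extends by zero to a function on $(\mathbb R/2\pi\mathbb Z)^{2d}$ with Lipschitz constant at most $R^Cw^2$.

Smoothly truncating its Fourier series to $|m|,|m'|\leq m_*$ changes $\Psi_{ii'}$ by at most $R^Cw^2/m_*$. We choose $C_3$ so that this error contributes at most $w^2/2$ to~\eqref{e:w1}. The remaining $\mathcal O(m_*^{2d})$ coefficients are bounded using~\eqref{e:hess} and~\eqref{e:fourier}. For these, $\sigma_m\geq R^{-C\omega^2}$, because $\omega(m_*)\leq2\omega$. We obtain $w^2\leq R^{C\omega^2}(1+\mathcal H+w)$, which implies the lemma.
\end{proof}

\subsection{The Hessian is rarely large}

\begin{lemma}\label{l:prob}
For fixed $\lambda\in R\Omega$, $\alpha,\alpha'$, and $T\geq1$,
$$
\mathbb P\Big[\,|D(\lambda)|\geq\exp(-R^{d+2}),\ \ |\partial_\alpha\partial_{\alpha'}\log D(\lambda)|\geq T\Big]\leq CR^{2d+4}\,T^{-1/2}.
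$$
\end{lemma}

\begin{proof}
By polarization it suffices to treat the second derivative along a vector $v$ which is a coordinate vector or a sum of two. Put $L'=R^{d+2}$. Cover the part of a line $X+sv$ inside the parameter cube by $\mathcal O(1)$ intervals of length $s_0/2$.

Suppose that an interval contains a point of the cube where $|D|\geq e^{-L'}$. By Lemma~\ref{l:det}, we can apply Lemma~\ref{l:cartan} in the variable $s$, on the disc of radius $s_0$ about this point. It gives $|\partial_s^2\log D|<T/2$ on the interval, outside of $CL'$ subintervals of length $C(L'/T)^{1/2}$. Fubini's theorem finishes the proof.
\end{proof}

\begin{lemma}\label{l:most}
For each $A$ there is $N$ such that almost surely, for all large $R\in2^{\mathbb N}$,
\begin{equation}\label{e:most}
\|\bN\|+\|\bW\|+|\Im\lambda^2|^{-1}\leq R^{N\omega^2}
\end{equation}
for all $\lambda\in R\Omega'$ outside a set $\mathcal E_R$ of area at most $R^{-A}$.
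\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:cartan} on $\Omega$, with $z_0=i$ and $\eta$ a large negative power of $R$, to $D(Rz)$ and to each $H_\nu(Rz)$ with $\nu<C_0R$. We find $A_1$ such that, for every $X$, the conditions~\eqref{e:regular} hold on $R\Omega'$ outside a set of area $R^{-A}/2$.

Lemma~\ref{l:hessian} involves $\mathcal O(m_*^{2d})$ pairs $\alpha,\alpha'$. Take $T=R^{C\omega}$ with $C$ large. By Lemma~\ref{l:prob}, each fixed $\lambda$ satisfies both~\eqref{e:regular} and $\mathcal H\geq T$ with probability at most $R^{-A-3}$. The expected area of the set of such $\lambda$ is therefore $\mathcal O(R^{-A-1})$. By Markov's inequality and the Borel--Cantelli lemma, almost surely this area is at most $R^{-A}/2$ for all large dyadic $R$. At the remaining points, Lemma~\ref{l:hessian} gives~\eqref{e:most}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:resolvent}}

Choose dyadic $R$ with $R\leq|\lambda|<2R$. The function $v=\log^+\|\one R_g\one\|$ is subharmonic on the disc of radius $|\lambda|^{-A}/2$ about $\lambda$. By Lemmas~\ref{l:cartan} and~\ref{l:det}, $\|v\|_{L^2(R\Omega')}\leq CR^{d+2}$.

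Apply Lemma~\ref{l:most} with $4A+2d+6$ in place of $A$. By the Cauchy--Schwarz inequality, $\mathcal E_R$ contributes $o(1)$ to the mean of $v$ over the disc. Outside $\mathcal E_R$ we have $v\leq C\omega^2\log R$ by~\eqref{e:woodbury}. The mean value inequality gives~\eqref{e:resolvent}. \qed

\medskip
From now on we use Theorem~\ref{t:resolvent} with $A=d+3$. There are $\mathcal O(R^{d+1})$ resonances in $R\Omega'$. Therefore
\begin{equation}\label{e:discs}
\begin{gathered}
\text{the points excluded in Theorem~\ref{t:resolvent} with $R/2\leq|\lambda|\leq3R$}\\
\text{are covered by discs whose radii add up to $\mathcal O(R^{-2})$.}
\end{gathered}
\end{equation}

\section{Proof of the Weyl laws in strips}\label{s:strips}

\subsection{Upper bound}\label{s:upper}

\begin{lemma}\label{l:upper}
For every $g$, all $\beta,\e>0$, and all sufficiently small $c>0$,
$$
R^{-d}\N(R,\beta)\leq(1+\e)\V(c\log R)+\mathcal O(R^{-1/4}).
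$$
\end{lemma}

\begin{proof}
1. We use complex scaling $r\mapsto r+if(r)$ on the ends. Here $f$ is smooth, $f=0$ for $r\leq2$, $0<f'\leq1/2$ for $r>2$, $f\leq Crf'$, and $f/r$ is constant for large $r$. The resonances counted by $\N(R,\beta)$ correspond, with multiplicity, to eigenvalues $z=h^2\lambda^2$ of the scaled operator $P_f$, see~\cite[\S4.5]{DZ}. On the ends,
$$
P_f=(hD_r)^*(1+if')^{-2}hD_r-(r+if)^{-2}h^2\Delta_{\mathbb S^{d-1}}+h\,b(r)\,hD_r
$$
with $b=\mathcal O(|f''|+f'+f/r)$. Since $f,f'\geq0$, Glaeser's inequality gives $f'^2\leq Cf$ and $f''^2\leq Cf'$. In particular $b^2\leq Cf'$. Put
$$
\mathcal D(u)=\int f'|h\partial_ru|^2+r^{-3}f\,|h\nabla_{\mathbb S^{d-1}}u|^2\ \geq\ C^{-1}\int r^{-1}f\,|h\nabla u|^2 .
$$
Integration by parts gives
\begin{equation}\label{e:dissip}
\begin{gathered}
\Im\langle P_fu,u\rangle\leq-C^{-1}\mathcal D(u)+Ch^2\|u\|^2,\qquad\|(P_f-P)u\|^2_{H_h^{-1}}\leq C\mathcal D(u),\\
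\Re\langle P_fu,u\rangle\geq C^{-1}\|h\,du\|^2-Ch^2\|u\|^2 .
\end{gathered}
\end{equation}

2. We construct an escape function. Take $[0,1]$-valued cutoffs as follows:
\begin{itemize}
\item $\theta\in C_c^\infty((1-\e,4+\e))$, equal to $1$ near $[1,4]$;
\item $\zeta\in C_c^\infty(\{r<5\})$, equal to $1$ near $\{r\leq4\}$;
\item $\zeta_1\in C_c^\infty(\{r<7\})$, equal to $1$ on $\{r\leq6\}$.
\end{itemize}
With $t=c\log R$ and $\eta=\e/\beta$, put
$$
a=\theta(p)\,\zeta\,(\zeta_1\circ\Phi_t),\qquad q=\theta(p)^2\zeta^2-a^2,\qquad G=\eta^{-1}\zeta\int_0^tq\circ\Phi_{-s}\,ds .
$$
Since $q\circ\Phi_{-t}=0$ on $\{r\leq6\}$, we have $\eta H_pG=q$ on $\{r\leq4\}$. Fix $\rho$ very small. If $c$ is small, then $a,q,G,e^{\pm G}-1\in\mathcal S_\rho$. By~\eqref{e:calculus}, $E=I+\Op(e^G-1)$ is invertible and
$$
P_G:=E^{-1}P_fE=P_f-ih\big(\Op(H_{p_f}G)+o(1)\big),
$$
where $p_f$ is the principal symbol of $P_f$.

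3. Let $\psi(z)$ be a real polynomial in $(z+1)^{-1}$ with $|\psi-\theta^2|\leq\e$ on $[0,\infty)$. We claim that for small $h$ and all $u\in H^2(M)$ with $\|u\|=1$,
\begin{equation}\label{e:form}
\Re\langle\psi(P_G)u,u\rangle+\frac\eta h\Im\langle P_Gu,u\rangle\leq\|\Op(a)u\|^2+3\e .
\end{equation}
By~\eqref{e:dissip}, the operators $\mathcal R_G=(P_G+1)^{-1}$ and $\mathcal R=(P+1)^{-1}$ are uniformly bounded $H_h^{-1}\to H^1_h$. If $\mathcal D(u)\geq h^{1/2}$, the left-hand side of~\eqref{e:form} is at most $Ch^{-\rho}-C^{-1}h^{-1/2}<0$. So assume $\mathcal D(u)\leq h^{1/2}$. The errors below are uniform in $u$.

Put $Y=P_f-P$. Then $Y\mathcal R-\mathcal RY=\mathcal R[P,Y]\mathcal R$ is $\mathcal O(h)$ from $L^2$ to $H_h^{-1}$. By induction, $\|Y\mathcal R^ju\|_{H_h^{-1}}=o(1)$ for each $j$. The resolvent identity then gives $\mathcal R_G^ju=\mathcal R^ju+o(1)$, so $\psi(P_G)u=\psi(P)u+o(1)$.

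Next, $\|P(1-\zeta)u\|_{H_h^{-1}}\leq C\mathcal D(u)^{1/2}+Ch=o(1)$. Since $\theta$ vanishes near $0$, it follows that $\theta(P)(1-\zeta)u=o(1)$. By~\eqref{e:funcal},
\begin{equation}\label{e:form1}
\Re\langle\psi(P_G)u,u\rangle\leq\Re\langle\Op(\theta(p)^2\zeta^2)u,u\rangle+\e+o(1).
\end{equation}

The symbol $q_1=\eta H_{\Re p_f}G-q$ vanishes for $r\leq2$. It is $\mathcal O(h^{-\rho}f^{1/4})$, by Glaeser's inequality for $r\leq4$ and trivially for $r\geq4$. Hence $q_1\geq-\e-C_\e h^{-4\rho}f\theta_1$, for a fixed cutoff $\theta_1\in C_c^\infty(T^*M\setminus0)$. Since $\xi\neq0$ on $\supp\theta_1$, we have $\|\Op(f\theta_1)u\|\leq C\mathcal D(u)^{1/2}+Ch\leq Ch^{1/4}$. So~\eqref{e:norms} and~\eqref{e:dissip} give
$$
\frac\eta h\Im\langle P_Gu,u\rangle\leq-\Re\langle\Op(q)u,u\rangle+\e+o(1).
$$
Adding this to~\eqref{e:form1} proves~\eqref{e:form}.

4. Take the sum of the generalized eigenspaces of $P_G$ for the eigenvalues $z_j$ being counted. Choose an orthonormal basis of it in which $P_G$ is triangular. On the $j$-th basis vector, the left-hand side of~\eqref{e:form} equals
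$$
\Re\psi(z_j)+\eta h^{-1}\Im z_j\geq1-2\e-4\eta\beta=1-6\e .
$$
Summing over $j$ gives $(1-9\e)\N(R,\beta)\leq\|\Op(a)\|^2_{\HS}$.

A long geodesic segment in $\{r\leq7\}$ lies in $\B$, except for initial and final pieces of length at most $7$. Hence $\varphi_7(\supp a)\subset\{x\in\B,\ \tau_+\geq t\}$ for large $R$. By homogeneity, $(2\pi)^{-d}\|a\|_{L^2}^2\leq(1+C\e)\V(t)$. The lemma follows from~\eqref{e:norms} after decreasing $\e$.
\end{proof}

\subsection{Lower bound}

We now fix $g$ satisfying Theorem~\ref{t:resolvent}.

\begin{lemma}\label{l:rank}
There is $A_2$ with the following property. Fix $\beta_0>0$. Let $a\in\mathcal S_\rho$, $|a|\leq1$, be supported in a fixed compact subset of $\{x\in\B^\circ,\ 1<|\xi|_g<2\}$. If
$$
\beta_0\leq\beta\leq R^{1/4},\qquad A_2\,\omega(R)^2\beta^{-1}\log R\leq t\leq R^{1/4},
$$
then
$$
(1+o(1))\sqrt{\N(R,\beta)}\geq(1-o(1))\|\Op(a)\|_{\HS}-\|(1-\one)U(t)\Op(a)\|_{\HS}-\mathcal O(h^{1/4-d/2}).
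$$
\end{lemma}

\begin{proof}
Take $\e>0$ with $1+3\e<|\xi|_g<2-3\e$ on the fixed compact set. Put
$$
\psi(\lambda)=\frac1{\sqrt{\pi R}}\int_{(1+2\e)R}^{(2-2\e)R}e^{-(\lambda-s)^2/R}\,ds,\qquad\phi(\lambda)=e^{-ith\lambda^2}\psi(\lambda).
$$
In the strip $|\Im\lambda|\leq R^{1/4}$, the function $\psi$ is bounded, and $|\phi|\leq e^{-(R+|\lambda|)/C}$ unless $(1+\e)R<\Re\lambda<(2-\e)R$.

By~\eqref{e:discs} we can choose $x_1\in[R,(1+\e)R]$, $x_2\in[(2-\e)R,2R]$, and $\beta'\in[\beta/2,\beta]$ so that~\eqref{e:resolvent} holds on the boundary of the box $[x_1,x_2]+i[-\beta',1]$. On its bottom side $|\phi|\leq Ce^{-\beta t}$. For $s\geq0$, Cauchy's formula gives
$$
\phi(s)+\phi(-s)=\frac1{\pi i}\bigg(\int_{\Im\lambda=1}-\int_{\Im\lambda=-\beta'}\bigg)\frac{\lambda\,\phi(\lambda)}{s^2-\lambda^2}\,d\lambda .
$$
Substitute $s=\sqrt{-\Delta_g}$. By the spectral theorem, the term $\phi(-s)$ and the second integral have norm $\mathcal O(Re^{-\beta t}+R^{-\infty})$.

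Multiply the first integral by $\one$ on both sides, and move the top of the box to its other three sides. Each residue has rank at most the multiplicity of the pole. For large $A_2$ we obtain
\begin{equation}\label{e:finiterank}
\one U(t)\psi\big(\sqrt{-\Delta_g}\big)\one=T_0+o(1)_{L^2\to L^2},\qquad\operatorname{rank}T_0\leq\N(R,\beta).
\end{equation}

By~\eqref{e:calculus} and~\eqref{e:funcal}, the operator $\psi(\sqrt{-\Delta_g})\one\Op(a)-\Op(a)$ has Hilbert--Schmidt norm $o(1)\|\Op(a)\|_{\HS}+\mathcal O(h^{1/4-d/2})$. Let $\Pi_0$ be the orthogonal projection onto the range of $T_0$. Then~\eqref{e:finiterank} gives
$$
\|(I-\Pi_0)U(t)\Op(a)\|_{\HS}\leq\|(1-\one)U(t)\Op(a)\|_{\HS}+o(1)\|\Op(a)\|_{\HS}+\mathcal O(h^{1/4-d/2}).
$$
Also $\|\Pi_0U(t)\Op(a)\|_{\HS}\leq(1+o(1))\sqrt{\N(R,\beta)}$ by~\eqref{e:norms}. Add these two bounds and use that $U(t)$ is unitary.
\end{proof}

\subsection{Proof of Theorems~\ref{t:weyl} and~\ref{t:twosided}}

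The upper bounds follow from Lemma~\ref{l:upper}. In Theorem~\ref{t:twosided}, the remainder is absorbed by~\eqref{e:Vlower} when $c$ is small.

For the lower bounds, take $\theta\in C_c^\infty((1,2);[0,1])$ equal to $1$ on most of the interval, and put
$$
a_t=\theta(|\xi|_g)\,\chi_1\,(\chi_1\circ\Phi_t).
$$
By~\eqref{e:chi1}, $a_t=\theta$ where $\tau_-\geq1$ and $\tau_+\geq4t+1$. So~\eqref{e:exit} gives, for suitable $\theta$,
\begin{equation}\label{e:mass}
(2\pi)^{-d}\|a_t\|_{L^2}^2\geq(1-\e/2)\,\V(4t+2).
\end{equation}
There is $c_0>0$ such that~\eqref{e:egorov} applies to $a_t$ for $t\leq c_0\log R$. If $K\neq\emptyset$, we can also arrange by~\eqref{e:Vlower} that $\V(4t+2)\geq h^{1/10}$ in this range.

Suppose $\omega$ is bounded, and put $t=A_2(\sup\omega)^2\beta^{-1}\log R$. If $\beta$ is large, then $t\leq c_0\log R$. The symbol $a_t\circ\Phi_{-t}$ is supported over $\supp\chi_1$, so by~\eqref{e:egorov}
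$$
\|(1-\one)U(t)\Op(a_t)\|_{\HS}=\mathcal O(h^{1/5-d/2}).
$$
Lemma~\ref{l:rank} and~\eqref{e:mass} now prove Theorem~\ref{t:twosided}.

For Theorem~\ref{t:weyl} we must go beyond the range of Egorov's theorem. Put $t_0=c_0\log R$ and $a=a_{t_0}$. Then
$$
a\circ\Phi_{-t_0}-a=\theta\,\chi_1\,(\chi_1\circ\Phi_{-t_0}-\chi_1\circ\Phi_{t_0}).
$$
This vanishes unless $\max(\tau_+,\tau_-)\geq2t_0$ and $\min(\tau_+,\tau_-)<4t_0+1$. By~\eqref{e:exit}, that set has $\mu$-measure at most $2\Delta(t_0)$, where $\Delta(t_0)=\V(t_0)-\V(8t_0)$. Hence
$$
\|U(t_0)\Op(a)U(-t_0)-\Op(a)\|_{\HS}\leq Ch^{-d/2}\big(\Delta(t_0)^{1/2}+h^{1/5}\big).
$$
Given $\beta>0$, Lemma~\ref{l:rank} applies with $t=Jt_0$ for an integer $J\leq C\omega(R)^2\leq C'\omega(t_0)^2$. Telescoping the last bound $J$ times gives
$$
h^{d/2}\|(1-\one)U(t)\Op(a)\|_{\HS}\leq C\omega(t_0)^2\Delta(t_0)^{1/2}+o(1).
$$
By~\eqref{e:mass}, it follows that $\liminf R^{-d}\N(R,\beta)\geq\V(\infty)$ along any sequence of $R$ for which $\omega(t_0)^4\Delta(t_0)\to0$.

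If $\omega(t)^4(\V(t)-\V(\infty))\to0$, in particular if $\omega$ is bounded, every sequence has this property. In general some sequence does, because $\sum_j\Delta(8^j)<\infty$ and $\omega(8^j)=\mathcal O(\log j)$. \qed

\section{Proof of the expansion and of the global Weyl law}\label{s:global}

\subsection{Proof of Theorem~\ref{t:expansion}}

In odd dimensions $R_g(-\bar\lambda)$ is the complex conjugate of $R_g(\lambda)$. So the polynomial bound~\eqref{e:resolvent} holds for all arguments of $\lambda$. The functions $\Delta_g^jf$ are supported in $\B$, and
$$
R_g(\lambda)f=-\sum_{j<N}\lambda^{-2j-2}(-\Delta_g)^jf+\lambda^{-2N}R_g(\lambda)(-\Delta_g)^Nf .
$$
For large $N$ we conclude that, wherever~\eqref{e:resolvent} holds,
\begin{equation}\label{e:decay}
\|R_g(\lambda)f\|_{L^2(\B)}\leq C|\lambda|^{-2}\|(1-\Delta_g)^Nf\| .
\end{equation}
By~\eqref{e:discs}, this is the case on circles $|\lambda|=R_j\in[j,j+1]$, for large $j$. For $t\geq0$ we have
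$$
u(t)=\frac1{2\pi}\int_{\Im\lambda=1}e^{-it\lambda}R_g(\lambda)f\,d\lambda .
$$
Close the contour by the arcs $\{|\lambda|=R_j,\ \Im\lambda\leq1\}$. They contribute $\mathcal O(e^t/R_j)$, which proves~\eqref{e:expansion}.

The radii of all the excluded discs have a finite sum. So for almost every $\beta$, the line $\Im\lambda=-\beta$ meets only finitely many discs and no resonance. Stopping the deformation at this line and using~\eqref{e:decay} gives the remainder bound.

Finally, $u(t)/t\to f$ as $t\to0$. So by~\eqref{e:expansion}, $f$ lies in the closed span of the generalized resonant states. The admissible $f$ are dense in $L^2(\B)$. Indeed, by finite speed of propagation they include $\hat\theta(\e\sqrt{-\Delta_g})v$ for $v\in C_c(\B^\circ)$, even $\theta\in C_c^\infty(\mathbb R)$, and small $\e$. \qed

\subsection{Comparison with a decoupled problem}

Let $\mathcal Z$ be the set of resonances of $g$. Let $\mathcal Z_0$ consist of the square roots, of both signs, of the Neumann eigenvalues of $(\B,g)$, together with $n_e$ copies of the Dirichlet resonances of the exterior of the unit ball.

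\begin{lemma}\label{l:compare}
Put $\kappa=1/(2d+2)$. Almost surely, for large dyadic $R$ and all smooth $\phi$ supported in $\Omega'$,
$$
\bigg|\sum_{\lambda\in\mathcal Z}\phi(\lambda/R)-\sum_{\lambda\in\mathcal Z_0}\phi(\lambda/R)\bigg|\leq CR^{d-\kappa/3}\|\phi\|_{C^2}.
$$
\end{lemma}

\begin{proof}
Let $\widetilde Q_0$ be $\widetilde Q$ with its boundary term removed, and let $\Delta_{\rm N}$ be the Neumann Laplacian of $(\B,g)$. Put
$$
\bE_0=\operatorname{diag}\big(I-\Lambda^2\Pi\widetilde Q_0^{-1}\Pi,\ I\big),\qquad D_0=\det(\bH\bE_0).
$$
Then
\begin{equation}\label{e:E0}
\bE_0^{-1}=\operatorname{diag}\big(I+\Lambda^2\Pi(-\Delta_{\rm N}-\lambda^2)^{-1}\Pi,\ I\big).
\end{equation}
The zeros of $D_0$ in $R\Omega$ are the points of $\mathcal Z_0$, by Lemma~\ref{l:hankel}. Moreover, $D_0$ satisfies the same bounds as $D$ in Lemma~\ref{l:det}. Since $\Delta\log|D|$ is $2\pi$ times the counting measure of the zeros, it suffices to show that
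\begin{equation}\label{e:L1}
\big\|\log|D/D_0|(R\,\cdot)\big\|_{L^1(\Omega')}=\mathcal O(R^{d-\kappa/3}).
\end{equation}

We first claim that
\begin{equation}\label{e:lowrank}
\bE=\bE_0+Y_1+Y_2,\qquad\operatorname{rank}Y_1=\mathcal O(R^{d-1/2}),\qquad\|Y_2\|=\mathcal O(R^{-\kappa}).
\end{equation}
The boundary coordinates contribute rank $\mathcal O(R^{d-1})$. So it suffices to decompose $\Lambda^2(\widetilde Q^{-1}-\widetilde Q_0^{-1})$ in this way on $L^2(\B)$. Put $V=\Lambda^2(I-\Pi)$. Then
$$
\widetilde Q^{-1}-\widetilde Q_0^{-1}=(I+\widetilde Q^{-1}V)\big((\widetilde Q+V)^{-1}-(\widetilde Q_0+V)^{-1}\big)(I+V\widetilde Q_0^{-1}),
$$
and the outer factors are bounded by~\eqref{e:coercive}.

Let $v$ be $\Lambda^2$ times the middle factor applied to a unit vector. Then $\|v\|\leq C$, $\|dv\|\leq CR$, and $(-\Delta_g+\Lambda^2-\lambda^2)v=0$ in $\B^\circ$. Caccioppoli's inequality shows that $v$ has norm $\mathcal O(R^{-\kappa})$ outside the layer $\{1-r\leq R^{\kappa-1}\}$. Cut this layer into $\mathcal O(R^{d-1/2})$ cells of size $R^{-1-\kappa}$. By the Poincar\'e inequality, replacing $v$ by its mean on each cell makes an error $\mathcal O(R^{-\kappa})$. This proves~\eqref{e:lowrank}.

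Now use Lemma~\ref{l:most} with $A$ large. The set $\mathcal E_R$ contributes $\mathcal O(1)$ to~\eqref{e:L1}, by the $L^2$ bound in Lemma~\ref{l:cartan}. Off $\mathcal E_R$, the matrices $\bE$, $\bE^{-1}=I+\bW\bZ$, $\bE_0$, and $\bE_0^{-1}$ have norms at most $R^{C\omega^2}$. So $\log|D/D_0|=\mathcal O(R^d\omega^2\log R)$ there. This suffices in the band $|\Im\lambda|\leq R^{1-\kappa/2}$, whose relative area is $\mathcal O(R^{-\kappa/2})$.

Outside the band, \eqref{e:E0} gives $\|\bE_0^{-1}\|\leq CR^{\kappa/2}$. So adding $Y_2$ to $\bE_0$ changes $\log|\det|$ by $\mathcal O(R^{d-\kappa/2})$. Adding $Y_1$ then changes it by $\mathcal O(R^{d-1/2}\omega^2\log R)$, since both matrices and their inverses have norms at most $R^{C\omega^2}$. This proves~\eqref{e:L1}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:global}}

By rescaling $\phi$, Lemma~\ref{l:compare} holds for all large $R$ when $\phi$ is supported in $\Omega'\cap\{1/3\leq|z|\leq3\}$.

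1. Take $\phi$ with values in $[0,1]$, equal to $1$ near $[1,2]$, and supported in the $\e$-neighborhood of this interval. The exterior of the ball has at most $C\e^{3/2}R^d$ resonances with $|\lambda|\leq3R$ and $|\arg\lambda|\leq2\e$, for large $R$, by~\cite{SZ93}. Lemma~\ref{l:compare} and the Weyl law for $\Delta_{\rm N}$ give $\limsup R^{-d}\N(R,\beta(R))\leq\V(0)$.

For the lower bound we may assume $\beta(R)\leq R^{1/4}$. Apply Lemma~\ref{l:rank} with a fixed symbol $a$ and a fixed $t>0$ so small that $\Phi_t(\supp a)$ lies over $\B^\circ$. By~\eqref{e:egorov}, the lower limit is at least $(2\pi)^{-d}\|a\|_{L^2}^2$. This can be made arbitrarily close to $\V(0)$.

2. Both $\mathcal Z$ and $\mathcal Z_0$ are locally finite and symmetric under $\lambda\mapsto-\bar\lambda$. Using this symmetry and a dyadic partition of unity, we extend Lemma~\ref{l:compare} to every fixed radial $\phi\in C_c^\infty(\mathbb C)$ which is constant near $0$. The set $\mathcal Z_0$ has the stated asymptotics, by the Weyl law and~\cite[Theorem~1]{St06}. Approximating the indicator function of the unit disc from above and below finishes the proof. \qed

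\section{Examples}\label{s:examples}

\subsection{Prescribed trapping}

Let $g_0$ be any smooth metric with Euclidean ends, scaled so that it is Euclidean on the collars. If the $\sigma_m$ are small enough, then $r^2$ stays strictly convex along geodesics in the collars. So $g$ has the same trapped set as $g_0$, and equals $g_0$ near it. Moreover, for large $t$,
$$
\V_{g_0}(t+C)\leq\V(t)\leq\V_{g_0}(t-C).
$$
Choose $\omega\to\infty$ so slowly that $\omega(t)^4(\V_{g_0}(t-C)-\V_{g_0}(\infty))\to0$, and take $k=\infty$. Theorem~\ref{t:weyl} then gives~\eqref{e:weyl}. Thus \emph{every} smooth metric has arbitrarily small smooth perturbations, supported away from the trapped set, which satisfy the Weyl law in every strip.

\subsection{Cylindrical trapping}

For the manifold of revolution with a cylindrical part in~\cite[\S7.2]{DG}, $\V(t)$ is comparable to $1/t$. For its small perturbations with bounded $\omega$, Theorem~\ref{t:twosided} gives almost surely, for large $\beta$,
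$$
C^{-1}R^d/\log R\leq\N(R,\beta)\leq CR^d/\log R .
$$

\subsection{Hyperbolic trapping}

If $K\neq\emptyset$ and $\omega$ is bounded, then~\eqref{e:twosided} and~\eqref{e:Vlower} give $\N(R,\beta)\geq R^{d-C/\beta}$ for large $\beta$ and $R$. For a smooth metric whose trapped set is hyperbolic and has dimension $1+2\delta$ in $S^*M$, the fractal Weyl bound is $\N(R,\beta)=\mathcal O(R^{1+\delta+\e})$ for all $\beta,\e>0$, see~\cite{SZ07}. When $1+\delta<d$, this bound therefore fails in deep strips for almost every perturbation with bounded $\omega$, however large the finite smoothness $k$ is.

\begin{thebibliography}{DLMF}

\bibitem[AM]{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).

\bibitem[Bo]{Bo} J. Bourgain, \emph{An approach to Wegner's estimate using subharmonicity}, J. Stat. Phys. 134 (2009).

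\bibitem[BZ]{BZ} N. Burq and M. Zworski, \emph{Resonance expansions in semi-classical propagation}, Comm. Math. Phys. 223 (2001).

\bibitem[CPV]{CPV} F. Cardoso, G. Popov, and G. Vodev, \emph{Asymptotics of the number of resonances in the transmission problem}, Comm. PDE 26 (2001).

\bibitem[C+]{CLY} E. Ching, P. Leung, A. Maassen van den Brink, W. Suen, S. Tong, and K. Young, \emph{Quasinormal-mode expansion for waves in open systems}, Rev. Mod. Phys. 70 (1998).

\bibitem[Ch]{Ch} T. Christiansen, \emph{Schr\"odinger operators and the distribution of resonances in sectors}, Anal. PDE 5 (2012).

\bibitem[Cu]{Cu} T. Cunningham, \emph{Schr\"odinger operators with generic potentials achieve maximal resonance density}, arXiv:2606.09358.

\bibitem[DV]{DV} T.-C. Dinh and D.-V. Vu, \emph{Asymptotic number of scattering resonances for generic Schr\"odinger operators}, Comm. Math. Phys. 326 (2014).

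\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}.

\bibitem[DG]{DG} S. Dyatlov and J. Galkowski, \emph{Fractal Weyl laws and wave decay for general trapping}, Nonlinearity 30 (2017), arXiv:1703.06515.

\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, AMS, 2019.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[LSW]{LSW} D. Lafontaine, E. Spence, and J. Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math. 74 (2021).

\bibitem[L+]{La} P. Lalanne, W. Yan, K. Vynck, C. Sauvan, and J.-P. Hugonin, \emph{Light interaction with photonic and plasmonic resonances}, arXiv:1705.02433.

\bibitem[Po]{Po} G. Popov, \emph{Invariant tori, effective stability, and quasimodes with exponentially small error terms I, II}, Ann. Henri Poincar\'e 1 (2000).

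\bibitem[Sc]{Sc} E. Schenck, \emph{Resonances near the real axis for manifolds with hyperbolic trapped sets}, arXiv:1806.06745.

\bibitem[Sj90]{Sj90} J. Sj\"ostrand, \emph{Geometric bounds on the density of resonances for semiclassical problems}, Duke Math. J. 60 (1990).

\bibitem[Sj09]{Sj09} J. Sj\"ostrand, \emph{Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations}, Ann. Fac. Sci. Toulouse 18 (2009), arXiv:0802.3584.

\bibitem[Sj14]{Sj14} J. Sj\"ostrand, \emph{Weyl law for semi-classical resonances with randomly perturbed potentials}, M\'em. Soc. Math. Fr. 136 (2014), arXiv:1111.3549.

\bibitem[SZ93]{SZ93} J. Sj\"ostrand and M. Zworski, \emph{Estimates on the number of scattering poles near the real axis for strictly convex obstacles}, Ann. Inst. Fourier 43 (1993).

\bibitem[SZ07]{SZ07} J. Sj\"ostrand and M. Zworski, \emph{Fractal upper bounds on the density of semiclassical resonances}, Duke Math. J. 137 (2007).

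\bibitem[St99]{St99} P. Stefanov, \emph{Quasimodes and resonances: sharp lower bounds}, Duke Math. J. 99 (1999).

\bibitem[St03]{St03} P. Stefanov, \emph{Sharp upper bounds on the number of resonances near the real axis for trapping systems}, Amer. J. Math. 125 (2003).

\bibitem[St06]{St06} P. Stefanov, \emph{Sharp upper bounds on the number of the scattering poles}, J. Funct. Anal. 231 (2006).

\bibitem[TZ98]{TZ98} S.-H. Tang and M. Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. 5 (1998).

\bibitem[TZ00]{TZ00} S.-H. Tang and M. Zworski, \emph{Resonance expansions of scattered waves}, Comm. Pure Appl. Math. 53 (2000).

\bibitem[Zw87]{Zw87} M. Zworski, \emph{Distribution of poles for scattering on the real line}, J. Funct. Anal. 73 (1987).

\bibitem[Zw89]{Zw89} M. Zworski, \emph{Sharp polynomial bounds on the number of scattering poles of radial potentials}, J. Funct. Anal. 82 (1989).

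\bibitem[Zw12]{Zw12} M. Zworski, \emph{Semiclassical analysis}, AMS, 2012.

\bibitem[Zw17]{Zw17} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017).

\end{thebibliography}

\end{document}
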